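\documentclass[a4paper,oneside,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\bC{\mathbb C}
\def\bN{\mathbb N}
\def\bP{\mathbb P}
\def\bQ{\mathbb Q}
\def\bR{\mathbb R}
\def\cO{\mathcal O}
\def\cJ{\mathcal J}
\def\fa{\mathfrak a}
\def\fb{\mathfrak b}
\def\fc{\mathfrak c}
\def\fm{\mathfrak m}
\def\one{\mathbf 1}
\def\n{\noindent}
\def\ord{\mathop{\rm ord}\nolimits}
\def\vol{\mathop{\rm vol}\nolimits}
\def\hvol{\mathop{\widehat{\rm vol}}\nolimits}
\def\ini{\mathop{\rm in}\nolimits}
\def\Re{\mathop{\rm Re}\nolimits}

\begin{document}
\centerline{\LARGE\bf A sharp lower bound for log canonical}
\vskip3mm
\centerline{\LARGE\bf thresholds on singular hypersurfaces}
\vskip1cm

\n
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
{\bf Abstract.} Let $X=\{f=0\}$ be an $n$-dimensional hypersurface germ with a rational singularity, let $\alpha$ be the minimal exponent of $f$, and put $d=(n+1)/\alpha$. We show that the log canonical threshold and the multiplicity of any ideal $\fa$ of finite colength on $X$ satisfy $c(X,\fa)^n\,e(\fa)\ge d\,(n+1-d)^n$, and we determine all cases of equality. Thus the normalized volume of every rational hypersurface singularity is bounded below, explicitly and sharply, by a single Hodge-theoretic invariant. The singularity need not be isolated or carry a torus action. It follows that the hypersurface singularities of given dimension with $\alpha\ge1+\varepsilon$ have only finitely many normalized volumes. The proof uses oscillatory integrals to find a suitable arc on $X$, and then degenerates to monomial ideals along this arc.

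\vskip0.5cm
\n Keywords and Phrases: log canonical threshold, multiplicity, minimal exponent, normalized volume.

\section{Notation and main results}

\n
Throughout, $0$ is a point of a smooth complex variety $U$ of dimension $N=n+1$, with local ring $(R,\fm)$ and local coordinates $x=(x_1,\ldots,x_N)$. We shrink $U$ whenever convenient. We fix a nonzero $f\in R$ of multiplicity $m\ge2$ and put $X=\{f=0\}$. For an ideal with generators $g_i$, we write $|\fa|=\max|g_i|$, and $e(\fa)$ denotes the Hilbert--Samuel multiplicity. For proper ideals of finite colength $\fb\subset R$ and $\fa\subset\cO_{X,0}$, and for $0\le\gamma<1$, the log canonical thresholds are
\begin{align*}
c(U,\gamma X;\fb)&=\sup\big\{c:\ |f|^{-2\gamma}|\fb|^{-2c}\text{ is integrable near $0$ on }U\big\},\\
c(X,\fa)&=\sup\big\{c:\ |\fa|^{-2c}\,|dx/df|^2\text{ is integrable near $0$ on }X\big\}.
\end{align*}
By a divisorial valuation we mean a positive rational multiple $v$ of $\ord_F$, where $F$ is a prime divisor over $U$ with center $0$. Its log discrepancy is $A(v)$, and its volume is $\vol(v)=\lim_j N!\,j^{-N}\dim R/\{v\ge j\}$.

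At a smooth point, de Fernex, Ein and Musta\c{t}\u{a} [dFEM04] proved that
$$c(U,0;\fb)\ge N/e(\fb)^{1/N},\leqno(1.1)$$
and Demailly and Ph\d{a}m [DP14] refined this by means of the mixed multiplicities of $\fb$. At a log terminal point, the best constant in the analogous inequality is
$$\hvol(X,0)=\inf_{\fa}\ c(X,\fa)^n\,e(\fa).\leqno(1.2)$$
By [Liu18], this is the normalized volume introduced in [Li18]. Each ideal gives an upper bound for it, whereas a lower bound has to control all ideals at once. Ours is expressed through the following invariant of M.~Saito.
\medskip

\n{\bf Definition 1.3.} {\it The Bernstein--Sato polynomial of $f$ at $0$ is the monic polynomial $b(s)$ of least degree for which $P(s)f^{s+1}=b(s)f^s$, for some differential operator $P(s)$ defined near $0$ and polynomial in $s$. The minimal exponent $\alpha=\alpha(f)$ is the negative of the largest root of $b(s)/(s+1)$.}
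\medskip

\n
The roots of $b$ are negative rational numbers. We shall use the following known facts.
\begin{itemize}
\item[(a)] $\alpha>1$ if and only if $X$ has a rational singularity at $0$ [Sai93]. In this case $X$ is canonical and $(U,X)$ is purely log terminal [KM98, 5.24 and 5.50]. In particular $A(v)>v(f)$ for every divisorial valuation $v$.
\item[(b)] $\alpha\le N/m$, with equality if the projectivized tangent cone is smooth [MP20, Theorem~E(3)].
\item[(c)] The minimal exponent does not increase under restriction to a smooth subvariety on which the function is not identically zero [MP20, Theorem~E(1)].
\item[(d)] $\alpha\big(f(x)+g(y)\big)=\alpha(f)+\alpha(g)$ [Sai94, Theorem~0.8].
\end{itemize}
We assume from now on that $\alpha>1$, and we put
$$d=N/\alpha,\qquad\text{so that}\quad m\le d<N.$$

\n{\bf Theorem 1.4.} {\it Every proper ideal $\fa\subset\cO_{X,0}$ of finite colength satisfies
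$$c(X,\fa)^n\,e(\fa)\ \ge\ d\,(N-d)^n\ =\ \frac{N^N(\alpha-1)^n}{\alpha^N}.$$
Equality holds if and only if $d=m$ and some positive powers of $\fa$ and of the maximal ideal have the same integral closure.}
\medskip

\n
There is a companion statement on $U$, which reduces to (1.1) for $\gamma=0$.
\medskip

\n{\bf Theorem 1.5.} {\it If $0\le\gamma\le(N-\alpha)/n$, then every $\fm$-primary ideal $\fb$ satisfies
$$c(U,\gamma X;\fb)\ \ge\ \Big(1-\frac\gamma\alpha\Big)\frac{N}{e(\fb)^{1/N}}.$$}

\n
H\"older's inequality and (1.1) would only give the factor $1-\gamma$, because integrability of powers of $|f|$ detects $\min(\alpha,1)$ rather than $\alpha$.
\medskip

\n{\bf Corollary 1.6.} {\it We have $\hvol(X,0)\ge d(N-d)^n$. For fixed $n$ and $\varepsilon>0$, the $n$-dimensional hypersurface singularities with $\alpha\ge1+\varepsilon$ satisfy
$$\hvol(X,0)\ge N^N\varepsilon^n/(1+\varepsilon)^N.$$
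Their normalized volumes form a finite set, and their K-semistable Fano cone degenerations lie in a bounded family.}
\medskip

\n{\it Proof.} The inequalities follow from (1.2) and Theorem 1.4, since $d(N-d)^n$ is decreasing for $d\in[1,N]$. Every log terminal germ degenerates to a K-semistable Fano cone with the same normalized volume [XZ25]. In a fixed dimension, such cones of volume at least $\delta>0$ form a bounded family and have finitely many volumes [XZ24].\qed
\medskip

\n
For instance, $k$-Du Bois hypersurface singularities are characterized by $\alpha\ge k+1$ ([JKSY22], [MOPW23]), so for $k\ge1$ the corollary applies to them with $\varepsilon=k$. Some hypothesis on $\alpha-1$ is needed: the surface singularity $A_k$ has $\alpha=1+1/(k+1)$ and normalized volume $4/(k+1)$.
\medskip

\n{\bf Remark 1.7.} By (b), the bound is attained at every ordinary point of multiplicity $m\le n$, and more generally whenever $\alpha=N/m$. For other values of $\alpha$ we do not know the best constant. For the surface singularity $E_8$ the bound is $0.0271\ldots$, and the normalized volume is $1/30$. We have no analogous result for complete intersections of higher codimension.

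For the cone over a smooth Fano hypersurface $V\subset\bP^n$, the theorem says that the canonical valuation minimizes the normalized volume, so that $V$ is K-semistable by [Li17]. On this special case, see [XZ26, Problem~6], the stability results of [Fuj19], [AZ22], [AZ23], and [LX26] for quartics. Theorem 1.4 applies to arbitrary germs, for which there is no grading and no evident candidate for the minimizing valuation.
\medskip

\n{\bf Remark 1.8.} The closest result relating the minimal exponent to stability is that of Park [Par25]: a hypersurface of degree $m\ge3$ in $\bP^n$ whose minimal exponent is at least $N/m$ is GIT semistable. For monomial valuations one has $A(v)\ge\alpha\,v(f)$ [CDM24], and Proposition 2.2 below is a substitute for this inequality, which fails for general valuations.

The degeneration to monomial ideals comes from [dFEM04] and [DP14]; see [dF06] for its effect on multiplier ideals. The concave function of (3.4) is a local form of the Chebyshev transform of [WN14]. The link between oscillatory integrals, the integrals of $|f|^{2s}$ and $b(s)$ is classical ([Ber72], [Igu78]). So are the problem of uniformity in the phase (see [Kar86]) and the method of high moments used in Lemma 2.1.

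\section{Oscillatory integrals and sublevel sets}

\n
The minimal exponent enters through the decay of oscillatory integrals. In this section $h_1,\ldots,h_r\in\fm$, all integrals are taken with respect to Lebesgue measure, and $C$ denotes a constant that may change from line to line.
\medskip

\n{\bf Lemma 2.1.} {\it For every $0<\beta<\alpha$ there are $\delta>0$ and a smooth function $\chi\ge0$, equal to $1$ near $0$ and with arbitrarily small support, such that
$$I(\mu,a)=\int e^{\,i\Re\mu(f+\sum a_jh_j)}\,\chi$$
satisfies $|I(\mu,a)|\le C|\mu|^{-2\beta}$ for all $\mu\in\bC^*$ and all $a\in\bC^r$ with $|a|\le\delta$.}
\medskip

\n{\it Proof.} Let $k$ be a large integer, and consider on $U^{2k}\times\bC^r$ the function
$$G(x^1,\ldots,x^{2k},a)=\sum_{l=1}^{2k}(-1)^l\Big(f+\sum_ja_jh_j\Big)(x^l).$$
Restricting to $a=0$ and using (c) and (d), we get $\alpha(G)\ge2k\alpha$. Let $P(s)G^{s+1}=b(s)G^s$ be the Bernstein--Sato equation of $G$ at the origin. Choose $\chi$, and a cut-off function $\chi_1(a)\ge0$ equal to $1$ for $|a|\le2\delta$, so that this equation holds near the support of $\Xi=\chi(x^1)\cdots\chi(x^{2k})\chi_1(a)$. Put
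$$J(\mu)=\int|I(\mu,a)|^{2k}\chi_1(a)=\int e^{\,i\Re\mu G}\,\Xi\ \ge0,\qquad Z(s)=\int|G|^{2s}\,\Xi.$$
Iterating the equation $l$ times and integrating by parts gives, for $\Re s\gg0$,
$$b(s)b(s+1)\cdots b(s+l-1)\,Z(s)=\int G^l|G|^{2s}\,\Xi_l(s),$$
where $\Xi_l(s)$ is smooth, compactly supported and polynomial in $s$. The right-hand side is holomorphic for $\Re s>-l/2$. In the half-plane $\Re s>-2k\alpha$, the product on the left has only simple zeros, at negative integers. Hence in this half-plane $Z$ has at most simple poles, at negative integers.

For $\varepsilon>0$ we have $\int J(\mu)e^{-\varepsilon|\mu|^2}=\pi\varepsilon^{-1}\int e^{-|G|^2/4\varepsilon}\,\Xi$. Multiplying by $\varepsilon^{-\sigma}$ and integrating in $\varepsilon$, we find for small $\sigma>0$
$$\int_\bC J(\mu)\,|\mu|^{2\sigma-2}=\pi\,4^\sigma\,\frac{\Gamma(\sigma)}{\Gamma(1-\sigma)}\,Z(-\sigma).$$
The zeros of $1/\Gamma(1-\sigma)$ cancel the poles of $Z(-\sigma)$, so the right-hand side is holomorphic for $0<\Re\sigma<2k\alpha$. On the left, the integral over $|\mu|\le1$ is holomorphic for $\Re\sigma>0$, and the integral over $|\mu|\ge1$ is the Laplace transform of a positive measure. By Landau's theorem, such a transform is singular at its abscissa of convergence. The integral therefore converges for $\sigma=2k\alpha-1$.

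Now let $|\mu_0|\ge2$, $|a_0|\le\delta$ and $\eta=|I(\mu_0,a_0)|$. The function $I$ is bounded and its gradient is $O(1+|\mu|)$. So $|I|\ge\eta/2$ on a ball of radius $\eta/(C|\mu_0|)$ around $(\mu_0,a_0)$ in $\bC^{r+1}$, and we may assume $\chi_1=1$ on this ball. Consequently
$$\eta^{2k}\,\big(\eta/|\mu_0|\big)^{2r+2}\,|\mu_0|^{4k\alpha-4}\le C,\qquad\text{that is,}\qquad\eta\le C\,|\mu_0|^{-\frac{2k\alpha-r-3}{k+r+1}}.$$
For $k$ large the last fraction exceeds $2\beta$. For $|\mu|\le2$ the estimate is trivial.\qed
\medskip

\n
The next statement says that sublevel sets of functions of low order cannot concentrate too closely around $X$.
\medskip

\n{\bf Proposition 2.2.} {\it Suppose that $0$ is the only common zero of the $h_j$. Let $\lambda_j>0$, $\varphi=\max_j\lambda_j^{-1}\log|h_j|$ and $0<\gamma<1$. Let $w$ be a divisorial valuation such that
\begin{itemize}
\item[(i)] $w(h_j)\ge\lambda_j$ for all $j$;
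\item[(ii)] $|f|^{-2\gamma}e^{-2\kappa\varphi}$ is integrable near $0$ for every $\kappa<A(w)-\gamma\,w(f)$;
\item[(iii)] $w(f)>\max_j\lambda_j$.
\end{itemize}
Then $A(w)\ge\alpha\,w(f)$.}
\medskip

\n{\it Proof.} Put $D=w(f)$ and $\lambda=\max\lambda_j$. Fix $D'\in(\lambda,D)$ and $\beta\in(0,\alpha)$, and take $\chi,\delta$ from Lemma 2.1. Let $\rho:\bC\to[0,1]$ be smooth, compactly supported and equal to $1$ on the unit disk. Write $\rho(z)=\int\hat\rho(\mu)e^{i\Re\mu z}$, where $\hat\rho$ is a Schwartz function. For small $\tau>0$ set
$$\Theta=\chi\prod_j\rho\big(h_j/\tau^{\lambda_j}\big),\qquad V=\int\Theta\ \rho\big(f/\tau^D\big).$$

Write $w=\nu^{-1}\ord_F$, and take a chart at a general point of $F$, on a smooth model, in which $F=\{t=0\}$. By (i), the integrand of $V$ equals $1$ on the image of $\{|t|\le\tau^{1/\nu}/C\}$. The Jacobian vanishes to order $\nu A(w)-1$ along $F$, whence
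$$V\ge C^{-1}\tau^{2A(w)}.\leqno(2.3)$$

To bound $V$ from above, we write $\rho(f/\tau^D)=\tau^{2D}\int\hat\rho(\tau^D\mu)e^{i\Re\mu f}$ and insert $1=\rho(\tau^{D'}\mu)+\big(1-\rho(\tau^{D'}\mu)\big)$. This splits $V$ into a low frequency part $V_1$ and a high frequency part $V_2$.

We have $V_1=\int\Theta\,K(f)$, where
$$K(z)=\tau^{2(D-D')}\int_\bC\hat\rho(\tau^{D-D'}\mu)\,\rho(\mu)\,e^{\,i\Re(\mu z/\tau^{D'})}.$$
The amplitude in this integral has fixed support and derivatives bounded uniformly in $\tau$. Therefore
$$|K(z)|\le C\tau^{2(D-D')}\big(1+|z|/\tau^{D'}\big)^{-2}\le C\tau^{2(D-D')+2\gamma D'}|z|^{-2\gamma}.$$
The support of $\Theta$ shrinks to $0$, and $e^\varphi\le C\tau$ on it. By (ii), $\int\Theta\,|f|^{-2\gamma}\le C\tau^{2\kappa}$ for $0<\kappa<A(w)-\gamma D$. Thus for every $\varepsilon>0$
$$|V_1|\le C\,\tau^{2A(w)+2(1-\gamma)(D-D')-\varepsilon},$$
and $V_1$ is negligible in comparison with (2.3).

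In $V_2$ only frequencies $|\mu|\ge\tau^{-D'}$ occur. Fourier inversion in each factor of $\Theta$ gives
$$\int\Theta\,e^{i\Re\mu f}=\int_{\bC^r}I(\mu,a)\prod_j\hat\rho(\xi_j)\,d\xi,\qquad a_j=\xi_j\,\tau^{-\lambda_j}/\mu.$$
If $|\xi|\le\delta\tau^{\lambda-D'}$, then $|a|\le\delta$ and Lemma 2.1 applies. Since $D'>\lambda$, the remaining $\xi$ contribute less than any power of $\tau$, uniformly in $\mu$. As $\tau^{2D}\int|\hat\rho(\tau^D\mu)|$ is constant, we get $|V_2|\le C\tau^{2\beta D'}$. Comparison with (2.3) yields $A(w)\ge\beta D'$. It remains to let $\beta\to\alpha$ and $D'\to D$.\qed

\section{Proof of the main theorem}

\n
Both theorems follow from one estimate for valuations on $U$.
\medskip

\n{\bf Proposition 3.1.} {\it Let $v$ be a divisorial valuation, $D=v(f)$ and $B=A(v)-D$. If $\alpha D\ge A(v)$, then
$$D\,B^n\vol(v)\ \ge\ d\,(N-d)^n.$$}

\n
The statement is unchanged when $v$ is replaced by a multiple. By (a), $B>0$. We put
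$$\lambda=\frac B{\alpha-1},\qquad s=\frac\lambda d,\qquad\text{so that}\quad B+\lambda=Ns,\quad s<\lambda\le D.$$
Since $B=(N-d)s$, we have to prove that $\vol(v)\ge\lambda/(Ds^N)$.
\medskip

\n{\bf (3.2) The toric estimate.}
\smallskip

\n
Let $\epsilon_0,\ldots,\epsilon_N$ be the standard basis of $\bR^{N+1}$, let $\one$ be their sum, and write $|p|=\sum p_i$. Given $0<\theta<\lambda$, put
$$Q=(\theta,1,0,\ldots,0),\qquad P_0=(\lambda,1,1,\ldots,1),\qquad P_1=(\theta,2,1,\ldots,1).$$
{\it Let $\Phi$ be a concave, $1$-homogeneous function on the open positive orthant, with $\Phi(p)\ge|p|$. Assume that $\Phi(p+jQ)\ge jD$ for all $p$ and all $j>0$, and that $\Phi(P_0)$ and $\Phi(P_1)$ are at most $D+Ns$. Then
$$\int e^{-\Phi}\ \ge\ \frac{\lambda}{D\,s^N}.$$
If equality holds, then inside the cone spanned by $Q,\epsilon_1,\ldots,\epsilon_N$ the function $\Phi$ is the linear form with values $D,s,\ldots,s$ on these vectors.}
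\smallskip

\n
Indeed, the orthant is the union of two simplicial cones with disjoint interiors,
$$C_0=\big\langle Q,\ (\lambda-\theta)\epsilon_0,\ \epsilon_2,\ldots,\epsilon_N\big\rangle,\qquad C_1=\big\langle Q,\ \epsilon_1,\ \epsilon_2,\ldots,\epsilon_N\big\rangle.$$
The determinants of these systems of generators have absolute values $\lambda-\theta$ and $\theta$, and $P_i$ is the sum of the generators of $C_i$. Let $L_i\ge\Phi$ be a linear form with $L_i(P_i)=\Phi(P_i)$. Its values on the generators of $C_i$ are positive, their sum is at most $D+Ns$, and $L_i(Q)\ge D>s$. By the arithmetic-geometric inequality their product is at most $Ds^N$, with equality only for the values $D,s,\ldots,s$. Hence
$$\int e^{-\Phi}\ \ge\ \int_{C_0}e^{-L_0}+\int_{C_1}e^{-L_1}\ \ge\ \frac{(\lambda-\theta)+\theta}{D\,s^N},$$
and the assertion on equality follows as well.
\medskip

\n{\bf (3.3) Construction of an arc.}
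\smallskip

\n
{\it After replacing $v$ by a multiple, we may assume that $v$ takes integer values, that $\lambda$ is an integer, and that there are a holomorphic arc $y(t)$ in $X$ with $y(0)=0$ and a holomorphic vector field $\zeta(t)$ along it such that
$$\ord_t\,g(y)\ge\min(v(g),\lambda),\qquad\ord_t\,dg_y(\zeta)\ge\min(v(g),\lambda)\leqno(*)$$
for all $g\in\bC\{x\}$, while $\ord_t\,df_y(\zeta)=\lambda$.}
\smallskip

\n
There are finitely many ideals $\{v\ge\nu\}\subset R$ with $0<\nu\le\lambda$. Let $h_1,\ldots,h_r$ be the union of systems of generators of these ideals, and put $\lambda_j=\min(v(h_j),\lambda)$. Choose $M>0$ such that all $M/\lambda_j$ are integers, and let $\fb$ be the $\fm$-primary ideal generated by the $h_j^{M/\lambda_j}$. Then $v(\fb)\ge M$. Any valuation $w$ with $w(\fb)\ge M$ satisfies $w\ge\min(v,\lambda)$.

Fix a log resolution of $(U,X,\fb)$. For each of its divisors $F$ with center $0$, let $w_F$ be the multiple of $\ord_F$ with $w_F(\fb)=M$. Let $\kappa_0>0$ be the minimum of $A(w_F)-w_F(f)$. The pair $(U,X+\frac{\kappa_0}M\fb)$ is log canonical, and testing it on $v$ gives $\kappa_0\le B$. Among the divisors attaining the minimum, choose $F$ with $w_F(f)$ smallest, and put $w=w_F$. For $\gamma<1$ close to $1$, the same divisor minimizes $A(w_F)-\gamma\,w_F(f)$. So $w$ satisfies conditions (i) and (ii) of Proposition 2.2. If $w(f)>\lambda$, that proposition would give
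$$(\alpha-1)\,w(f)\le A(w)-w(f)=\kappa_0\le B=(\alpha-1)\lambda,$$
which is absurd. On the other hand $w(f)\ge\min(D,\lambda)=\lambda$. Hence $w(f)=\lambda$.

Next we find a chart in which $F$ meets the strict transform of $X$ transversally. Represent $\frac{\kappa_0}M\fb$ by an effective $\bQ$-divisor $\Delta$ built from general elements of $\fb$. Then $(U,X+\Delta)$ is log canonical and $F$ has log discrepancy $0$ for it. For small $\eta>0$, the pair $(U,(1-\eta)(X+\Delta))$ is Kawamata log terminal and $F$ has log discrepancy less than $1$. By [BCHM10, Corollary 1.4.3], there is a projective birational morphism $\pi:Y\to U$, with $Y$ normal and $\bQ$-factorial, whose only exceptional divisor is $F$. As $U$ is smooth, $\pi^{-1}(0)=F$. The strict transform $\widetilde X$ therefore meets $F$, necessarily in codimension two, and $(Y,\widetilde X+F)$ is log canonical.

Near the generic point of a component of $\widetilde X\cap F$, pass to a finite cover $Y'$, \'etale in codimension one, on which $F$ and $\widetilde X$ become Cartier divisors $\{t=0\}$ and $\{u=0\}$. The pair $(Y',\{tu=0\})$ is log canonical [KM98, 5.19 and 5.20]. Let $Z$ be a component of $\{t=u=0\}$. Every exceptional divisor $E$ over the generic point of $Z$ has log discrepancy at least $\ord_E(t)+\ord_E(u)\ge2$ with respect to $Y'$. So $Y'$ is terminal, hence smooth, at this codimension two point, and log canonicity forces $\{tu=0\}$ to be a normal crossing there. Thus $t,u$ belong to a system of coordinates at a general point of $Z$.

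In these coordinates, the map $\Psi:Y'\to U$ has the following properties: $g\circ\Psi$ is divisible by $t^{\ord_Fg}$ for every $g$, and $f\circ\Psi$ is $t^{\ord_Ff}u$ times a unit. Put
$$y(t)=\Psi(t,0,\ldots,0),\qquad\zeta(t)=\frac{\partial\Psi}{\partial u}(t,0,\ldots,0).$$
Write $w=\nu^{-1}\ord_F$, and choose a positive integer $k$ such that $k\nu v$ takes integer values. After replacing $v$ by $k\nu v$ and $t$ by $t^k$, the inequality $w\ge\min(v,\lambda)$ gives $(*)$, and $w(f)=\lambda$ gives $\ord_t\,df_y(\zeta)=\lambda$.
\medskip

\n{\bf (3.4) Reduction to monomial ideals along the arc.}
\smallskip

\n
Let $\theta$ be the order in $t$ of the covector $df_{y(t)}$. Since $df(0)=0$, we have $\theta\ge1$. Since $\zeta(0)=0$ by $(*)$, we have $\theta<\lambda$. Choose $T(t)\in GL_N(\bC\{t\})$ such that, in the coordinates $z=T(t)\big(x-y(t)\big)$ of $\cO=\bC\{t,x\}=\bC\{t,z\}$,
$$f=t^\theta z_1+O(|z|^2).$$
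Extend $v$ to $\cO$ by $\tilde v\big(\sum t^ig_i(x)\big)=\min_i\big(i+v(g_i)\big)$. This is a divisorial valuation in dimension $N+1$, with log discrepancy $A(v)+1$. Its volume is $\vol(v)$, because the colength of $\{\tilde v\ge j\}$ is the sum of the colengths of the ideals $\{v\ge i\}$ for $1\le i\le j$.

Order the monomials $t^bz^a$ by comparing lexicographically the tuples
$$(|a|,\,a_1,\ldots,a_N,\,b).$$
For $0\ne h\in\cO$, let $\ini(h)=(b,a)\in\bN^{N+1}$ be the exponent of its smallest monomial. Then $\ini(hh')=\ini(h)+\ini(h')$ and $\ini(f)=Q$. Define
$$\Phi_0(p)=\max\big\{\tilde v(h):\ \ini(h)=p\big\},\qquad p\in\bN^{N+1}.$$
This function is superadditive, and $|p|\le\Phi_0(p)\le C|p|$, the upper bound being Izumi's inequality. Hence $\Phi(p)=\sup_k\Phi_0(kp)/k$, defined first at rational points, extends to a continuous, concave, $1$-homogeneous function on the open orthant. We have $\Phi\ge\Phi_0$ and $\Phi(p)\ge|p|$. Since $\Phi_0(Q)\ge D$, we also have $\Phi(p+jQ)\ge jD$.

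The monomials whose exponents satisfy $\Phi_0(p)<j$ are linearly independent modulo $\{\tilde v\ge j\}$. Counting the lattice points of $\{\Phi<j\}$ as $j\to\infty$, we get
$$\vol(v)\ \ge\ (N+1)!\,\big|\{\Phi<1\}\big|\ =\ \int e^{-\Phi}.\leqno(3.5)$$
Multiplier ideals let us return from $\Phi$ to $\Phi_0$.
\medskip

\n{\bf Lemma 3.6.} {\it For every $p\in\bN^{N+1}$, we have $\Phi_0(p)\ge\Phi(p+\one)-A(v)-1$.}
\medskip

\n{\it Proof.} Write $p=(b,a)$ and let $\ell<\Phi(p+\one)$. Choose a rational $\eta\in(0,1)$ so small that $p'=(b',a')=p+(1-\eta)\one$ satisfies $\Phi(p')>\ell$. There are $k\ge1$ and $G\in\cO$ with $\ini(G)=kp'$ and $\tilde v(G)>k\ell$. After truncation, $G$ is a polynomial in $(t,z)$. Choose positive integer weights $\omega_1,\ldots,\omega_N$ that induce our order on the monomials in $z$ of degree at most $\max(\deg G,|a|)$, and put
$$G_\varepsilon=\varepsilon^{-k\,\omega\cdot a'}\,G(t,\varepsilon^{\omega_1}z_1,\ldots,\varepsilon^{\omega_N}z_N)\ \in\ \bC[t,z,\varepsilon].$$
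Then $G_0=c(t)\,t^{kb'}z^{ka'}$ with $c(0)\ne0$. Since $\lfloor p'\rfloor=p$, the multiplier ideal $\cJ(G_0^{1/k})$ contains $c(t)t^bz^a$.

By the restriction theorem [Laz04, 9.5.1], this element is the value at $\varepsilon=0$ of some $H\in\cJ(G_\varepsilon^{1/k})\subset\bC[t,z,\varepsilon]$. This ideal is homogeneous for the grading $\deg t=0$, $\deg z_i=\omega_i$, $\deg\varepsilon=-1$, so we may take $H$ homogeneous. Then $h=H|_{\varepsilon=1}$ is the sum of $c(t)t^bz^a$ and of terms of larger weight, whence $\ini(h)=p$. The family is trivial over $\varepsilon\ne0$, so $h\in\cJ(G^{1/k})$. By the valuative description of multiplier ideals,
$$\tilde v(h)>\tilde v(G)/k-A(\tilde v)>\ell-A(v)-1.\eqno\qed$$
\smallskip

\n{\bf (3.7) End of the proof of Proposition 3.1.}
\smallskip

\n
Let $h=\sum t^ig_i(x)\in\cO$, and let $d_xh$ be its differential in the variables $x$. Applying $(*)$ to each $g_i$, we obtain
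$$\ord_t\,h(t,y)\ge\min(\tilde v(h),\lambda),\qquad\ord_t\,(d_xh)_y(\zeta)\ge\min(\tilde v(h),\lambda).$$
Suppose that $\ini(h)=P_0-\one$, so that the smallest monomial of $h$ is $t^{\lambda-1}$. Then $h(t,y)$ has order $\lambda-1$, and therefore $\tilde v(h)\le\lambda-1$.

Suppose next that $\ini(h)=P_1-\one$, so that the smallest monomial is $t^{\theta-1}z_1$. In our order, every monomial $t^bz_i$ with $i\ge2$ precedes this one, and so does not occur in $h$. Thus $(d_xh)_y$ is $t^{-1}df_y$ times a unit of $\bC\{t\}$. Its value on $\zeta$ has order $\lambda-1$, and again $\tilde v(h)\le\lambda-1$.

Hence $\Phi_0(P_i-\one)\le\lambda-1$ for $i=0,1$, and Lemma 3.6 gives
$$\Phi(P_i)\le A(v)+\lambda=D+B+\lambda=D+Ns.$$
All the hypotheses of (3.2) hold. Together with (3.5), this gives $\vol(v)\ge\lambda/(Ds^N)$.\qed
\medskip

\n{\bf (3.8) Proof of the inequalities in Theorems 1.4 and 1.5.}
\smallskip

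\n
Let $v$ be a divisorial valuation with $v(f)=D$. Let $\fc\subset\cO_{X,0}$ be an ideal of finite colength, generated by restrictions of functions on which $v\ge q>0$. Then
$$D\vol(v)\le e(\fc)/q^n.\leqno(3.9)$$
Indeed, $n$ general linear combinations $g_1,\ldots,g_n$ of these functions generate a reduction of $\fc$, so $(f,g_1,\ldots,g_n)$ is a regular sequence of colength $e(\fc)$. The ideal $\{v\ge j\}$ contains the products $f^bg^a$ with $bD+q|a|\ge j$. These generate an ideal of colength
$$e(\fc)\cdot\#\{(b,a):bD+q|a|<j\}\ \sim\ \frac{e(\fc)\,j^N}{N!\,Dq^n},$$
which proves (3.9).

Now let $\fa$ be as in Theorem 1.4, and let $\tilde\fa$ be its preimage in $R$. Take a log resolution of $(U,X,\tilde\fa)$. By adjunction, it carries a divisor $E$ with center $0$ which meets $\widetilde X$ and satisfies
$$c(X,\fa)=\big(A(\ord_E)-\ord_Ef\big)/q,\qquad q=\ord_E\tilde\fa.$$
Let $v$ be the monomial valuation with weights $(1,j)$ along a component of $E\cap\widetilde X$. Then $v(\tilde\fa)=q$, $D=\ord_Ef+j$ and $B=q\,c(X,\fa)$. For large $j$ we have $\alpha D\ge D+B$, so (3.9) and Proposition 3.1 give
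$$c(X,\fa)^ne(\fa)=B^ne(\fa)/q^n\ \ge\ D\,B^n\vol(v)\ \ge\ d(N-d)^n.\leqno(3.10)$$

For Theorem 1.5, let $v$ compute $c=c(U,\gamma X;\fb)$, normalized by $v(\fb)=1$. Put $\xi=v(f)/A(v)<1$ and $\xi_0=1/\alpha$. Then $c=(1-\gamma\xi)A(v)$ and $\vol(v)\le e(\fb)$. If $\xi\le\xi_0$, we conclude by (1.1), since $A(v)\ge c(U,0;\fb)$. If $\xi\ge\xi_0$, Proposition 3.1 reads
$$\xi(1-\xi)^nA(v)^N\vol(v)\ge N^N\xi_0(1-\xi_0)^n.$$
The function $(1-\gamma\xi)^N/\big(\xi(1-\xi)^n\big)$ is increasing for $1/(N-n\gamma)\le\xi<1$, and $1/(N-n\gamma)\le\xi_0$ by the hypothesis on $\gamma$. Hence $c^Ne(\fb)\ge N^N(1-\gamma\xi_0)^N$.\qed
\medskip

\n{\bf (3.11) The case of equality in Theorem 1.4.}
\smallskip

\n
Let $\fm_X$ be the maximal ideal of $\cO_{X,0}$. We have $e(\fm_X)=m$. By inversion of adjunction, blowing up $0$ shows that $c(X,\fm_X)\le N-m$. So if $d=m$, equality holds for $\fm_X$. The product $c^ne$ is unchanged under taking powers and integral closures, and this proves that the stated conditions are sufficient.

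Conversely, assume that equality holds for $\fa$. Take $v$ as in (3.10), rescale it as in (3.3), and put $q=v(\tilde\fa)$. Then
$$e(\fa)/q^n=D\vol(v)=\lambda/s^N=d/s^n,\leqno(3.12)$$
and equality holds in (3.2). For $a\in\bN^N$, the point $(0,a)+\one$ lies in $C_1$ and in the open orthant. Hence $\Phi\big((0,a)+\one\big)-s|a|$ is independent of $a$. By Lemma 3.6, there are $h_a\in\cO$ with $\ini(h_a)=(0,a)$ and $\tilde v(h_a)\ge s|a|-C$.

The restriction of $h_a$ to $t=0$ has smallest monomial $z^a$ and valuation at least $s|a|-C$. By Nakayama's lemma, the restrictions with $|a|=k$ generate $\fm^k\,\bC\{x\}$. Letting $k\to\infty$, we obtain $v(\fm)\ge s$. Now (3.9), applied to $\fm_X$, and (3.12) give $d\le m$. Therefore $d=m$.

Finally, choose an integer $j>0$ with $js\in\bN$, and put $\fc=\fa^{js}+\fm_X^{jq}$. By (3.12), both summands have multiplicity $m(jq)^n$. The ideal $\fc$ is generated by restrictions of functions on which $v\ge jsq$, so (3.9) and (3.12) give $e(\fc)\ge m(jq)^n$. The three multiplicities are thus equal. By Rees' theorem [Ree61], the ideals $\fa^{js}$, $\fc$ and $\fm_X^{jq}$ have the same integral closure.\qed

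\end{document}
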